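# Realizing the Alexander and Thurston norms of fibered 3-manifolds

Claude

*Autonomous unpublished manuscript*

## 1 Introduction

### 1.1 Statement of results

McMullen proved that the Alexander norm of a 3-manifold is at most its Thurston norm, with equality on fibered classes. Dunfield then found fibered manifolds on which the two norms differ elsewhere. I will show that, up to a common scale factor, McMullen's theorem is the only constraint. Any two rational polyhedral norms that obey it, in any dimension $n\ge2$, are the Alexander and Thurston norms of a closed, fibered, hyperbolic 3-manifold. In particular, every symmetric rational polytope is a Thurston norm ball up to scale. The main tool is a construction of 3-manifolds from hyperplane arrangements in a torus.

First, the definitions. All 3-manifolds are compact, connected and oriented. The *order* of a module over a Laurent polynomial ring is the gcd of the maximal minors of a presentation matrix. The Alexander polynomial $\Delta_M$ is the order of the first homology of the maximal free abelian cover of $M$. For $\phi\in H^1(M,\mathbb R)$, the Alexander norm $\|\phi\|_A$ is the largest value of $\phi(g-h)$, where $g$ and $h$ are monomials of $\Delta_M$.

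For a surface $S$, let $\chi_-(S)$ be the sum of $|\chi|$ over the components with $\chi<0$. The Thurston norm $\|\phi\|_T$ of an integral class is the least $\chi_-$ of a dual surface. It extends to a seminorm with polyhedral unit ball. The classes represented by fibrations over the circle are the integral points of the open cones over certain top-dimensional faces, the *fibered faces* [Th1]. I will call every class in these cones fibered.

**1.2 Theorem** ([Mc])**.** *Suppose $b_1(M)\ge 2$ and $\partial M$ is empty or consists of tori. Then $\|\cdot\|_A\le\|\cdot\|_T$, with equality on fibered classes.*

McMullen asked whether the two norms of a fibered manifold agree everywhere. This is Question A of [Du]. Question B there asks only whether a fibered face $F_T$ must equal the face $F_A$ of the Alexander ball containing it. Dunfield answered both in the negative, and Vidussi built closed examples from Dunfield's link [Vi]. These examples leave open how the two balls can sit relative to each other. Call a norm on $\mathbb R^n$ *rational* if its unit ball is a polytope with rational vertices.

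**Question C.** *Which pairs $(a,x)$ of rational norms on $\mathbb R^n$, $n\ge2$, are proportional to the pair $(\|\cdot\|_A,\|\cdot\|_T)$ of a fibered 3-manifold?*

**1.3 Theorem.** *Let $a\le x$ be rational norms on $\mathbb R^n$, $n\ge 2$. Let $F$ be a top-dimensional face of the unit ball of $x$ on which $a=x$. Then there are a closed hyperbolic 3-manifold $M$, an identification $H^1(M,\mathbb Z)=\mathbb Z^n$, and a number $K>0$ such that*
$$\|\cdot\|_A=Ka\qquad\text{and}\qquad\|\cdot\|_T=Kx,$$
*and the fibered classes of $M$ are exactly those in the open cones over $F$ and $-F$.*

Together with Theorem 1.2, this settles Question C.

**Answer.** *Exactly the pairs for which $a\le x$, with equality on some top-dimensional face of the unit ball of $x$.*

**1.4 Corollary.** *Let $n\ge2$.*

1. *Up to scale, every centrally symmetric $n$-dimensional rational polytope is the Thurston norm ball of a closed, fibered, hyperbolic 3-manifold.*
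2. *Up to scale, any two $(n-1)$-dimensional rational polytopes $F\subset F'$ in an affine hyperplane of $\mathbb R^n$ missing $0$ are the faces $F_T\subset F_A$ of such a manifold.*

For (1), take $a=x$. For (2), take as unit balls the convex hulls of $F\cup-F$ and $F'\cup-F'$.

Part (1) answers, up to scale, the realization problem for the Thurston norm [Ki, Question 9.1]. Thurston solved that problem for polygons, with no rescaling [Th1]. In higher dimensions, Sane realized polytopes that come from intersection norms on surfaces [Sa]. Cigna used graph manifolds to realize sums of absolute values of rational functionals, and obtained a general polytope only after subdividing the cones over its faces [Ci]. I know of no earlier result that gives all shapes in any dimension $n\ge3$.

The factor $K$ cannot be dropped from Theorem 1.3. A closed manifold with a primitive fibered class $\phi$ has $b_1\le\|\phi\|_T+3$. So the even-valued norm $x(y)=2\max|y_i|$ requires $K\ge(n-3)/2$. I do not determine the least $K$. I also do not treat degenerate seminorms, or prescribe more than one pair of fibered faces.

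### 1.5 Connection with flows in a torus

Here is the reason to expect the theorem. Cut a torus $\mathbb R^r/\Gamma$ into cells by hyperplanes. Replace each facet by a surface whose $-\chi$ is the flux of a constant vector field $u$ through it, and each cell by a handlebody. The hyperplanes become surfaces in a 3-manifold, and these bound the Thurston norm from above. If the handlebodies are products in the direction of $u$, the manifold fibers.

Now suppose the hyperplanes have normals $(\pm1,\dots,\pm1)$. All the coordinate vector fields then have the same unsigned flux through each facet. So one system of surfaces can be filled in to fiber in any of $r$ directions. The Alexander polynomial depends polynomially on the handlebodies, so a generic filling sees all $r$ directions at once, and its norm ball is a cube. Finally, every symmetric polytope is a section of a cube.

### 1.6 Outline of the paper

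Section 2 builds the manifolds, and Section 3 describes how their Alexander polynomials vary. Section 4 contains two lemmas on Dehn surgery. Section 5 proves Theorem 1.3.

### 1.7 Acknowledgments

Several ideas are borrowed. Separating the two norms by a change of monodromy that the Alexander polynomial cannot see is Dunfield's idea [Du, §2]. The weighted cycles of Section 2 are in the spirit of Turaev's norm on 2-complexes [Tu]. Lemma 3.2 is a version of Lescop's Alexander function [Le]. Lemma 4.1 is the analogue for surface bundles of the criterion for stratified links in [CRY]. The principle behind Lemma 4.2 goes back to Gabai [Ga].

## 2 Three-manifolds from hyperplane arrangements

### 2.1 Definitions

Let $r\ge2$, let $\Gamma\subset\mathbb Q^r$ be a lattice of rank $r$, and put $T=\mathbb R^r/\Gamma$. Identify $H^1(T,\mathbb R)$ with the dual of $\mathbb R^r$. Fix a finite spanning set $\Psi=-\Psi$ of nonzero rational functionals, and a rational $\epsilon>0$ with $\psi(\Gamma)\subset\epsilon\mathbb Z$ for all $\psi\in\Psi$.

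The *walls* $\{\psi\in\epsilon\mathbb Z\}$ cut $\mathbb R^r$ into convex polytopes, the *cells*. Their faces of codimension one and two are the *facets* and *ridges*. All choices below are $\Gamma$-invariant, and sums run over $\Gamma$-orbits. A *cycle* is a rational cellular $(r-1)$-cycle $z=\sum z_e\,e$ in $T$. The walls of $\psi$, cooriented by $\psi$ and weighted by $\epsilon$, form a cycle $z_\psi$ dual to $\psi$.

Fix a constant volume form, and let $\kappa$ be the volume of $T$. Write $\operatorname{fl}(e,u)$ for the flux of a constant vector field $u$ through a cooriented facet $e$. If $z$ is dual to $\phi$, then
$$\sum z_e\operatorname{fl}(e,u)=\kappa\,\phi(u).\tag{1}$$

A *frame* is built as follows. Assign to each oriented ridge a nonempty finite set of oriented circles. Assign to each oriented facet $e$ a connected oriented surface $\Sigma_e$ of genus at least 4, its *patch*. The boundary of $\Sigma_e$ consists of all the circles of all the ridges of $e$, attached with the same signs as those ridges have in $\partial e$. The frame $Y$ is the union of the patches, modulo $\Gamma$. Put $c_e=-\chi(\Sigma_e)$.

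The patches of the facets of a cell $p$ form a closed connected oriented surface $\Sigma_p$. A *filling* of $Y$ is obtained by attaching a handlebody $C_p$ along each $\Sigma_p$. Near a circle of the frame, a filling is the product of that circle with the plane normal to the ridge, divided into sectors by the facets. So a filling $N$ is a closed oriented 3-manifold. It comes with a connected $\Gamma$-cover, through which each functional on $\mathbb R^r$ defines a class in $H^1(N,\mathbb R)$.

Let $Z$ be the union of $Y$ with a collar of each $\Sigma_p$ in $C_p$. It is a neighborhood of $Y$ that does not depend on the filling. I will also write $C_p$ for the slightly smaller handlebody outside $Z$.

Given an integral cycle $z$ dual to $\phi$, take $|z_e|$ parallel copies of each patch, oriented by the sign of $z_e$. The signed number of sheets at each circle is zero, so the sheets can be joined up by disjoint annuli. The result is a closed oriented surface $S(z)\subset Z$. In every filling it is dual to $\phi$, and
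$$\chi_-(S(z))=\sum|z_e|\,c_e .\tag{2}$$

### 2.2 Product fillings

Say that $Y$ is *saturated* by $u\in\mathbb Q^r$ if $\psi(u)\ne0$ for all $\psi\in\Psi$, and $c_e=|\operatorname{fl}(e,u)|$ for all $e$. In that case, by (1), the right side of (2) for $z=z_\psi$ equals $\kappa|\psi(u)|$.

Suppose $Y$ is saturated by $u$. Let $R_p^-$ and $R_p^+$ be the unions of the patches of the facets through which $u$ enters and leaves $p$. Both are connected, because each of these two sets of facets projects along $u$ to a subdivision of a convex polytope. They have the same boundary. They also have the same Euler characteristic, because the total flux out of $p$ is zero.

So we may take $C_p$ to be the mapping cylinder of an orientation-reversing homeomorphism $R_p^-\to R_p^+$ that fixes the boundary, with the intervals over the boundary collapsed. If every $C_p$ has this form, the filling is a *$u$-product filling*, and I will write $C_p=R_p\times I$.

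Any two $u$-product fillings differ by regluing each $C_p$ along a slice, using a mapping class of $R_p$. Regluing by the $q$-th power of the Dehn twist about a curve is surgery on that curve with slope $\mu+q\ell$. Here $\mu$ is a suitably oriented meridian and $\ell$ is the longitude given by the slice. I will call $q$ the *coefficient* of the surgery.

The intervals in the $C_p$ fit together into a nonsingular flow transverse to the patches. Near a circle, the flow is modeled on the constant vector field that $u$ induces on the normal plane.

**2.3 Lemma.** *Let $N$ be a $u$-product filling, and coorient the facets by $u$.*

1. *If $z$ is an integral cycle with all $z_e>0$, then $S(z)$ is a union of fibers of a fibration of $N$ over the circle. The fibration can be chosen so that the slices $R_p\times\{t\}$ lie in fibers, with different $C_p$ meeting disjoint intervals of fibers.*
2. *Let $\phi$ be a rational point in the interior of the cone spanned by $\{\psi\in\Psi:\psi(u)>0\}$. Then a positive multiple of $\phi$ is dual to such a cycle, $\phi$ is fibered, and $\|\phi\|_T=\kappa\,\phi(u)$.*

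*Proof.* The surface $S(z)$ can be taken transverse to the flow. An orbit crosses it each time the orbit crosses $Y$, so it is a global cross-section. Cutting along it gives $S(z)\times I$. In this product the $C_p$ are flow boxes with disjoint projections to $S(z)$, and reparametrizing the flow gives (1).

For (2), write $\phi$ as a combination of all the given $\psi$ with positive rational coefficients. Take the same combination of the $z_\psi$ and clear denominators. Fibers minimize $\chi_-$ [Th1], so equations (1) and (2) give the norm. ∎

For any filling, let $\Lambda_p$ be the kernel of $H_1(\Sigma_p,\mathbb Q)\to H_1(C_p,\mathbb Q)$. This is a Lagrangian subspace. Let $w_p$ be the wedge product of the classes of a complete system of meridians of $C_p$. It is determined by $\Lambda_p$ up to sign.

**2.4 Proposition.** *Let $Y$ be saturated by $u$. Consider finitely many polynomials in the $w_p$, each homogeneous in every $w_p$, and each nonzero for some filling. Then there is a $u$-product filling $N$ with $b_1(N)=r$ for which all of them are nonzero.*

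*Proof.* I first show that the tuples $(\Lambda_p)$ of $u$-product fillings are Zariski dense in the product of the Lagrangian Grassmannians. This can be done one cell at a time.

Start with one product $C_p$. The subspace $W=H_1(R_p^+,\mathbb Q)$ is complementary to $\Lambda_p$, so the intersection form identifies $W$ with $\Lambda_p^*$. View $R_p^+$ as a disk with bands, with core curves $b_j$. For $j\ne k$, one of $b_j\pm b_k$ is represented by a simple closed curve. Hence there are simple closed curves $\gamma_1,\dots,\gamma_m$ in $R_p^+$ whose squares form a basis of $\operatorname{Sym}^2W$.

Twisting $t_j$ times about $\gamma_j$ acts on homology by $y\mapsto y+t_j\langle y,\gamma_j\rangle\gamma_j$. Apply the product of these maps to $\Lambda_p$. This defines a morphism from affine $m$-space to the Lagrangian Grassmannian. Its derivative at $0$ is an isomorphism onto the tangent space $\operatorname{Sym}^2\Lambda_p^*$. The Grassmannian is irreducible, so the image of $\mathbb Z^m$ is dense.

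Next, $H_1(N,\mathbb Q)$ is the quotient of $H_1(Z,\mathbb Q)$ by the $\Lambda_p$. So $b_1$ takes its least value on a nonempty Zariski open set. By density and irreducibility, it remains only to show that this value is $r$.

Take a product filling $N$ with $b_1$ least. If a knot is nonzero in rational homology, its meridian is rationally null-homologous in its exterior. A nontrivial surgery on it therefore just kills its class in rational homology, and lowers $b_1$. So every simple closed curve in a slice of $C_p$ is zero in $H_1(N,\mathbb Q)$.

It follows that every class in $H^1(N,\mathbb Q)$ vanishes on all the $C_p$, and is dual to a 2-cycle in $Y$. Such a 2-cycle is $\sum z_e\Sigma_e$ for a cycle $z$, so the class comes from $T$. Thus $b_1(N)=r$. ∎

## 3 The Alexander polynomial of a filling

Let $N$ be a closed 3-manifold with an epimorphism $\pi_1N\to H$, where $H$ is free abelian of rank at least 2. Let $\Delta_N^H\in\mathbb Z[H]$ be the order of the first homology of the $H$-cover. For $\phi\colon H\to\mathbb R$, the *$\phi$-width* of a polynomial is the largest value of $\phi(g-h)$ over its monomials.

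**3.1 Lemma.** *The $\phi$-width of $\Delta_N^H$ is at most $\|\phi\|_T$. If $\phi$ is fibered, then equality holds, the maximum and minimum of $\phi$ are each attained at a single monomial, and these two monomials have coefficients $\pm1$.*

*Proof.* Consider the first homology of the maximal free abelian cover relative to the preimage of a point. Its first elementary ideal is $\mathfrak m^2\cdot(\Delta_N)$, where $\mathfrak m$ is the augmentation ideal [Mc, Theorem 5.1].

The corresponding module for the $H$-cover is presented by the image of the same matrix, and the gcd of its first elementary ideal is $\Delta_N^H$ (compare [Du, §3]). The augmentation ideal of $\mathbb Z[H]$ has gcd $1$, because $H$ has rank at least 2. Hence $\Delta_N^H$ is the image of $\Delta_N$, and the inequality follows from Theorem 1.2.

If $\phi$ is fibered, the Alexander norm of $N$ equals the Thurston norm near $\phi$ and is linear there. So $\phi$ has a unique maximum and a unique minimum on the monomials of $\Delta_N$. Their coefficients are $\pm1$ [Du, §5], and neither term can cancel in $\mathbb Z[H]$. ∎

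**3.2 Lemma.** *Let $X$ be a 3-manifold whose boundary components $\partial_jX$ have genera $g_j\ge1$. Let $\pi_1X\to H$ be an epimorphism that is trivial on each of them. Then there is a $\mathbb Z[H]$-valued function $\Theta$, linear in each variable $w_j\in\bigwedge^{g_j}H_1(\partial_jX,\mathbb Z)$, with the following property. If $N$ is obtained from $X$ by attaching handlebodies whose meridians have wedge products $w_j$, then $\Delta_N^H=\Theta(w)$ up to a unit.*

*Proof.* Let $\tilde X$ be the $H$-cover, and put $g=\sum g_j$. Since $\tilde X$ is connected and noncompact, $H_2(\partial\tilde X)$ injects into $H_2(\tilde X)$. So the rank of $H_2(\tilde X)$ over $\mathbb Z[H]$ is at least the number of boundary components of $X$. As $\chi(X)=\sum(1-g_j)$, the module $H_1(\tilde X)$ has rank at least $g$.

The homology of the cover of $N$ is the quotient of $H_1(\tilde X)$ by the meridians $m_1,\dots,m_g$, taken in fixed lifts of the boundary components. If the rank exceeds $g$, take $\Theta=0$.

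Otherwise, present $H_1(\tilde X)$ by a matrix with $s$ rows and rank $s-g$. All wedge products of $s-g$ of its columns are proportional. By unique factorization, they are $\mathbb Z[H]$-multiples of a single primitive vector $\xi$. Let $d$ be the gcd of the multipliers. Once the $m_i$ are appended as columns, a nonzero maximal minor must use all of them. So the gcd of these minors is $d\,\xi\wedge m_1\wedge\dots\wedge m_g$, which has the required form. ∎

## 4 Links that lie in fibers

Let $N$ be a closed 3-manifold that fibers over the circle, with connected fiber $S$ of genus at least 2. Let $L$ be a nonempty link whose components are essential simple closed curves in distinct fibers. Identify the infinite cyclic cover with $S\times\mathbb R$ so that the preimage of $L$ is $\bigcup_{i\in\mathbb Z}\gamma_i\times\{i\}$. Two curves in $S$ *cross* if their geometric intersection number is positive.

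**4.1 Lemma.** *The exterior $E$ of $L$ is hyperbolic, provided that:*

1. *every essential simple closed curve in $S$ crosses some $\gamma_i$; and*
2. *whenever $i<j$ and $\gamma_i$ is isotopic to $\gamma_j$, some $\gamma_k$ with $i<k<j$ crosses them.*

*Proof.* The manifold $E$ is irreducible, because $N$ is irreducible and no component of $L$ lies in a ball. It is not Seifert fibered, because it has boundary and contains a closed incompressible surface of genus at least 2. By Thurston's hyperbolization theorem [Th2], it suffices to show that every incompressible torus is boundary parallel.

The fibers that contain components of $L$ meet $E$ in an incompressible surface, which cuts $E$ into copies of $S\times I$. Isotope the torus to meet this surface minimally. It is then cut into incompressible annuli. Each annulus either spans its product or is parallel to an annulus in one end. Call the second kind a *cap*. By minimality, the annulus to which a cap is parallel contains the component of $L$ at that end.

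Lift the torus to a torus or infinite annulus in $S\times\mathbb R$. Its curves of intersection with the integer levels are all isotopic to one curve $\alpha$. If the lift meets level $i$, then $\alpha$ does not cross $\gamma_i$. If it has a cap there, then $\alpha$ is isotopic to $\gamma_i$.

If there are no caps, then $\alpha$ violates (1). If both kinds of annuli occur, then a run of spanning annuli joins caps at levels $i<j$, which violates (2). So all the annuli are caps at a single level. The torus can then be isotoped into a collar of $\partial E$, so it is boundary parallel. ∎

**4.2 Lemma.** *Let $E$ be a hyperbolic 3-manifold with torus boundary components, and let $B>0$. One can exclude finitely many slopes on each torus so that every remaining closed Dehn filling $M$ is hyperbolic, and every integral class of $M$ with Thurston norm at most $B$ has a norm-minimizing dual surface contained in $E$.*

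*Proof.* The first claim is Thurston's Dehn filling theorem [Th2]. For the second, fix disjoint horocusps, and also exclude the slopes of length at most $6(B+1)$.

Take an incompressible norm-minimizing surface $S$ with no sphere or torus components. Isotope it to meet the filling solid tori in the least number $m$ of meridian disks. Then $S'=S\cap E$ is incompressible and boundary incompressible, and $|\chi(S')|\le B+m$.

The boundary slopes of such a surface have total length at most $6|\chi(S')|$. This is [Ag, Theorem 5.1], whose proof applies unchanged to a union of disjoint horocusps. If $m\ge1$, we get $6(B+1)m<6(B+m)$, which is false. So $m=0$. ∎

## 5 Construction of the manifold

I will use two arrangements. A fine one controls the Alexander norm, and a coarse one controls the Thurston norm.

### 5.1 The two arrangements

Put $H=\mathbb Z^n$, and regard $a$ and $x$ as norms on $V=\operatorname{Hom}(H,\mathbb R)$ with unit balls $B_a\supset B_x$. The face $F$ is dual to a common vertex $v_1$ of the dual balls $B_a^*\subset B_x^*$. On every other line through $0$ that contains a vertex of either dual ball, choose a point of $\partial B_a^*$. Call these points $v_2,\dots,v_r$, and define $\lambda_i\geq1$ by $\lambda_iv_i\in\partial B_x^*$. Then $\lambda_1=1$, and
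$$a(\phi)=\max_i|\phi(v_i)|,\qquad x(\phi)=\max_i\lambda_i|\phi(v_i)|.$$

For each $i$ such that $\lambda_iv_i$ is a vertex of $B_x^*$, choose an integral class $\xi_i$ with
$$\lambda_i\xi_i(v_i)>\lambda_j|\xi_i(v_j)|\quad\text{for all } j\ne i.$$
For each $i$ such that $v_i$ is a vertex of $B_a^*$, choose an integral class $\phi_i$ with
$$\phi_i(v_i)>|\phi_i(v_j)|\quad\text{for all } j\ne i.$$
Take $\phi_i=\xi_i$ whenever $v_i$ is a vertex of both dual balls, and arrange that $\phi_1(v_j)\ne0$ for all $j$.

A convex function that lies below a linear function on a cone, and meets it at an interior point, equals it on the cone. This gives the following test.

> **(C)** A seminorm equals $\kappa a$ if it is at most $\kappa a$ at the vertices of $B_a$ and at least $\kappa a$ at every $\phi_i$. The same holds for $x$, $B_x$ and the $\xi_i$.

Let $u_1,\dots,u_r$ be the standard basis of $\mathbb R^r$, and define $\pi\colon\mathbb R^r\to H\otimes\mathbb R$ by $\pi(u_i)=v_i$. This embeds $V$ in the dual of $\mathbb R^r$. Choose a lattice $\Gamma\subset\mathbb Q^r$ with $\pi(\Gamma)=H$, and put
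$$\Psi_a=\{(\pm1,\dots,\pm1)\},\qquad\Psi_x=\{(\pm\lambda_1^{-1},\dots,\pm\lambda_r^{-1})\}.$$
The *coarse* arrangement is defined by $\Psi_x$. The *fine* arrangement is defined by $\Psi_x\cup\Psi_a\cup\{\pm\phi_1\}$, with the same $\epsilon$. Every fine functional satisfies
$$0<|\psi(u_i)|\le|\psi(u_1)|\quad\text{for all } i.\tag{3}$$

Give each fine ridge two circles. Scale the volume form so that $|\operatorname{fl}(e,u_i)|$ is a large even integer for every fine facet $e$ and every $i$. Then for each $i$ there is a fine frame $Y_i$ saturated by $u_i$. Put $Y=Y_1$, with neighborhood $Z$.

The patches of $Y$ that lie in coarse walls combine into a frame $Y'\subset Y$ for the coarse arrangement. Let $Z'\subset Z$ be a thin neighborhood of it. Since $|\psi(\lambda_iu_i)|=|\psi(u_1)|$ for $\psi\in\Psi_x$, *the frame $Y'$ is saturated by every $\lambda_iu_i$.*

*Every $u_1$-product filling of $Y$ is also a $u_1$-product filling of $Y'$.* To see this, consider the union of the fine handlebodies in a coarse cell $Q$. The flow enters it through $R_Q^-$ and leaves through $R_Q^+$. By the convexity of $Q$, it touches their common boundary only from outside. An orbit crosses walls only in the direction of $u_1$, so it leaves after passing through finitely many fine cells. The union is therefore a product.

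### 5.2 Making room for surgery

The generic fillings have $b_1=r$, and we need $b_1=n$. I will remove the excess by surgery on a link $J$.

Apply Lemma 2.3 to $Y'$, $u_1$ and $\phi_1$. It gives a surface $S(z)\subset Z'$ that is a union of fibers in every $u_1$-product filling of $Y'$. The first homology of a fiber maps onto $\Gamma\cap\ker\phi_1$, which contains $\Gamma\cap\ker\pi$. Every homology class on a closed surface is a multiple of the class of a simple closed curve. So there are simple closed curves $J_1,\dots,J_{r-n}$, on disjoint parallel copies of a fiber in $Z'$, whose classes form a basis of $\ker\pi$. Let $J$ be their union.

Each vertex of $B_a$ is a rational convex combination of the elements of $\Psi_a$. Take the same combination of the cycles $z_\psi$ and clear denominators. By (2), some positive integral multiple $\phi$ of the vertex is dual to a surface in $Z$ with $\chi_-\le\kappa a(\phi)$. In the same way, each vertex of $B_x$ gives a surface in $Z'$ with $\chi_-\le\kappa x(\phi)$. Make these surfaces transverse to $J$, and choose an integer $k$ such that each meets $J$ in fewer than $k$ points.

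Now pass to the $k^n$-fold cover given by $\Gamma\cap\pi^{-1}(kH)$. Each $J_l$ lifts to closed curves. Keep one lift of each.

Let $S$ be one of the chosen surfaces, dual to $\phi$, and write $\phi(H)=d\mathbb Z$. Then $S$ is the preimage of $0$ under a map to $\mathbb R/\mathbb Z$, which lifts to a map from the cover to $\mathbb R/kd\mathbb Z$. The preimages of the sets $\{jd,\dots,jd+d-1\}$ are $k$ disjoint surfaces, permuted transitively by the covering group. Each is dual to $\phi/k$ and has $\chi_-$ equal to $k^{n-1}\chi_-(S)$. At least one of them misses the lifted link.

From now on, $\Gamma$, $\kappa$, $J$ and all the frames refer to this cover, and $H'=kH$. Since $\kappa$ has been multiplied by $k^n$, we have proved:

> **(S)** Each vertex of $B_a$ has a positive multiple $\phi$ dual to a closed surface in $Z\setminus J$ with $\chi_-\le\kappa a(\phi)$. Each vertex of $B_x$ has a positive multiple $\phi$ dual to a closed surface in $Z'\setminus J$ with $\chi_-\le\kappa x(\phi)$.

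### 5.3 The Alexander norm

For a filling $N$ of $Y$ and $q\in\mathbb Z^{r-n}$, let $N(q)$ be the result of surgery on each $J_l$ with coefficient $q_l$. Apply Lemma 3.2 to the exterior of $J$ in $Z$, with the group $H'$. It gives
$$\Delta^{H'}_{N(q)}=\Theta(w,q),$$
where $\Theta$ is linear in each $w_p$ and affine in each $q_l$.

Let $v_i$ be a vertex of $B_a^*$, and take a $u_i$-product filling $N_i$ of $Y_i$. By (3), we can turn $Y_i$ into a copy of $Y$ by adding small unknotted handles to its patches. The complementary pieces remain handlebodies, so $N_i$ is also a filling of $Y$.

The class $\phi_i$ lies in the interior of the cone spanned by $\{\psi\in\Psi_a:\psi(u_i)>0\}$. By Lemma 2.3, it is fibered in $N_i$, with Thurston norm $\kappa a(\phi_i)$. By Lemma 3.1, the value of $\Theta$ at $N_i$ and $q=0$ has monomials $h_i^\pm$ with
$$\phi_i(h_i^+-h_i^-)=\kappa a(\phi_i).$$
Let $D_i(w,q)$ be the product of the coefficients of $h_i^+$ and $h_i^-$ in $\Theta(w,q)$. It is nonzero at $N_i$ and $q=0$.

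Suppose $i\neq1$. The walls of $\phi_1$ in $Y_i$ show that in $N_i$,
$$\|\phi_1\|_T\le\kappa|\phi_1(v_i)|<\kappa a(\phi_1).$$
So $D_1$ vanishes at $N_i$ and $q=0$, and $D_i^2-D_1^2$ does not.

By Proposition 2.4, there is a $u_1$-product filling $N$ of $Y$ with $b_1(N)=r$ such that, at $q=0$,
$$D_i\ne0\ \text{ for all } i,\qquad D_i^2\ne D_1^2\ \text{ for } i\ne1.\tag{4}$$
Fix this $N$. Since the $D_i$ are polynomials in $q$, there are vectors $q$ satisfying (4) with all entries arbitrarily large. For such a $q$, the manifold $N(q)$ has three properties.

* **Its first homology modulo torsion is $H'$.** The classes of the $J_l$ are rationally independent, so the surgeries kill exactly their span $\ker\pi$ in rational homology.
* **Its Alexander norm is $\kappa a$.** The upper bound in (C) comes from (S) and Theorem 1.2. The lower bound comes from $D_i\ne0$.
* **$D_i\ne\pm1$ for $i\ne1$.** The link $J$ lies in fibers, so $\phi_1$ is still fibered. Lemma 3.1 then gives $D_1=\pm1$, and (4) applies.

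### 5.4 The Thurston norm

I will raise the Thurston norm to $\kappa x$ by surgeries that leave the Alexander polynomial unchanged. The lower bound will come from comparison with a second manifold $N'$.

Let $\lambda_iv_i$ be a vertex of $B_x^*$. Since $Y'$ is saturated by $\lambda_iu_i$, it has a $\lambda_iu_i$-product filling. By Lemmas 2.3 and 3.1, the polynomial $\Delta^{H'}$ of that filling has $\xi_i$-width $\kappa x(\xi_i)$. Apply Lemma 3.2 to $Z'$, and apply Proposition 2.4 to the extreme coefficients of these polynomials. We get a single $u_1$-product filling $N'$ of $Y'$ in which every $\xi_i$-width is at least $\kappa x(\xi_i)$. By Lemma 3.1,
$$\|\xi_i\|_T\ge\kappa x(\xi_i)\quad\text{in } N'.\tag{5}$$

Both $N$ and $N'$ are $u_1$-product fillings of $Y'$. So $N'$ is obtained from $N$ by regluing each coarse handlebody $R_Q\times I$ by a mapping class. Since $R_Q$ has genus at least 2, this class is a product of Dehn twists and their inverses about nonseparating curves $\beta_1,\dots,\beta_m$, where we may take $m\ge1$ [FM, Chapter 4]. On successive slices of $R_Q\times I$, place the curves
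$$s_0,\ \beta_1,\ s_1,\ \beta_1,\ s_2,\ \beta_2,\ s_3,\ \beta_2,\ \dots,\ \beta_m,\ s_{2m-1},\ \beta_m,\ s_{2m}.$$
Here $s_{2m}$ bounds a subsurface of genus 2, and every other $s_j$ bounds a subsurface of genus 1. Choose the $s_j$ so that any two consecutive curves in the list fill $R_Q$. This can be done by applying high powers of a pseudo-Anosov map.

Let $L\subset N$ consist of $J$ and these curves, for all $Q$, and let $E$ be its exterior. By Lemma 2.3, the components of $L$ lie in distinct fibers, and the curves of each $Q$ are consecutive in the circle direction.

The manifold $N'$ is a Dehn filling of $E$. To obtain it, use the appropriate coefficient $\pm1$ on the first copy of each $\beta_j$, and the trivial surgery everywhere else.

**5.5 Lemma.** *The manifold $E$ is hyperbolic.*

I will finish the theorem first, and prove the lemma afterwards.

*Proof of Theorem 1.3.* Let $M$ be obtained from $N$ by surgery on $L$ with the following coefficients:

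* $q_l$ on $J_l$, where $q$ satisfies (4);
* $t$ on each $s_j$;
* $t$ and $-t$ on the two copies of each $\beta_j$.

Take $t$ and the $q_l$ so large that Lemma 4.2 applies with $B=\kappa\max_i x(\xi_i)$. Then $M$ is hyperbolic. Each surgery is a regluing along a fiber, so $\phi_1$ is fibered in $M$.

The $s_j$ are null-homologous in $R_Q$, and the two twists about each $\beta_j$ cancel in homology. So the regluing of each coarse handlebody acts trivially on $H_1(\Sigma_Q)$. Thus $M$ and $N(q)$ are both obtained from the exterior of $J$ in $Z'$ by attaching handlebodies, with the same meridian classes. They have the same first homology, and by Lemma 3.2 they have the same Alexander polynomial. Hence the Alexander norm of $M$ is $\kappa a$.

The surfaces in $Z'\setminus J$ given by (S) survive in $M$. So $\|\cdot\|_T\le\kappa x$ in $M$. By Lemma 4.2, each $\xi_i$ has a norm-minimizing surface in $M$ that lies in $E$. The same surface is dual to $\xi_i$ in $N'$, because $\xi_i$ restricts to the same class on $E$ from both fillings. By (5), its $\chi_-$ is at least $\kappa x(\xi_i)$. The test (C) now shows that the Thurston norm of $M$ is $\kappa x$.

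The faces $\pm F$ are fibered, since $\phi_1$ lies in the open cone over $F$. Conversely, $a=x$ on any fibered face, so that face is dual to a common vertex $\pm v_i$ of $B_a^*$ and $B_x^*$. Then $\phi_i=\xi_i$ is fibered, and Lemma 3.1 gives $D_i=\pm1$. By Section 5.3, this forces $i=1$.

Finally, $H^1(M,\mathbb Z)=\operatorname{Hom}(kH,\mathbb Z)$, which multiplication by $k$ identifies with $\mathbb Z^n$. The theorem follows with $K=\kappa/k$. ∎

*Proof of Lemma 5.5.* I will check the two conditions of Lemma 4.1. Let $S$ be a fiber of $N$ that is a component of $S(z)$. It is a union of copies of coarse patches, so its genus is at least 4. Each handlebody $R_Q\times I$ lifts to $S\times\mathbb R$, and each lift projects to an incompressible subsurface of $S$.

For (1), suppose an essential curve $\alpha$ crosses no $\gamma_i$. The curves in each lifted $R_Q$ fill it. So $\alpha$ crosses no curve in any lifted $R_Q$, and is not isotopic to a nonperipheral curve of one.

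Each patch of $S$ is homotopic in $S\times\mathbb R$ into the boundary of a lifted handlebody. Hence $\alpha$ crosses no curve in any patch of $S$, including the boundary curves. It is therefore isotopic to the boundary of a patch, and so homotopic to a lifted circle of $Y'$.

Let $Q$ be the cell into which $u_1$ points from the ridge of that circle. The circle lies in the interior of $R_Q^-$. It is not peripheral there, because all patches have negative Euler characteristic. This is a contradiction.

For (2), suppose that $\gamma_i$ and $\gamma_j$ are isotopic, with $i<j$, and that no curve between them crosses them. Consecutive curves in one handlebody cross. So $\gamma_i$ is a lift of some top curve $s_{2m}$ or of some $J_l$, and $\gamma_j$ is a lift of some bottom curve $s_0$ or of some $J_l$.

A top curve cuts off genus 2, a bottom curve cuts off genus 1, and each $J_l$ is nonseparating. As $S$ has genus at least 4, these three types are distinct. Moreover, different $J_l$ are independent in $H_1(N,\mathbb Q)$. So $\gamma_i$ and $\gamma_j$ are lifts of the same $J_l$.

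The covering translation that takes one lift to the other preserves the isotopy class of $\gamma_i$. By periodicity, $\gamma_i$ then crosses none of the $\gamma_k$, which contradicts (1). ∎
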